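# Finite-energy instantons on Σ×ℂ and on ALG and ALH spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all finite-energy unitary instantons on Kähler surfaces whose ends are fibred by compact curves over a cone or a cylinder. They correspond to stable parabolic bundles on a compactification that satisfy an explicit semisimplicity condition at infinity. We assume no decay rate and nothing about the limit at infinity. The result proves the conjectured correspondence between instantons on $\Sigma\times\mathbb C$ and bundles on $\Sigma\times\mathbb P^1$, in every genus and rank. It also classifies the instantons on every ALG and ALH gravitational instanton.

## 1. Introduction

Biquard and Jardim [BJ] related $SU(2)$ instantons on $T^2\times\mathbb C$ with quadratic curvature decay to stable bundles on $T^2\times\mathbb P^1$. They raised the question of describing all instantons of finite energy. The best previous results known to me are these.

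* Mochizuki [M1] answered the question on $T^2\times\mathbb C$ in all ranks. He uses the translation symmetry of the torus, wild harmonic bundles and the Nahm transform.
* For a curve $\Sigma$ of any genus, Wehrheim [W] proved that the energy of an instanton on $\Sigma\times\mathbb C$ is quantized. These instantons are bubbles in the adiabatic limits of the Atiyah–Floer programme. She stated the conjecture that they correspond to holomorphic bundles on $\Sigma\times\mathbb P^1$.
* For cylindrical ends, Owens [O] treated rank two bundles of odd degree on $\Sigma\times S^1\times\mathbb R$, where the limits are irreducible. See also Guo [G], Charbonneau–Hurtubise [CH] for $T^3\times\mathbb R$, and Sá Earp [SE] for bundles that are stable at infinity.
* Venugopalan and Woodward [VW] classified affine vortices, the finite-dimensional analogue, when stabilizers are finite.
* Mochizuki [M2] proved an existence theorem relative to a given analytically stable reference metric, and named ALG and ALH spaces as natural targets.

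The main difficulty is that the limit at infinity may be a singular point of the moduli space of flat connections. In higher genus there is also no reduction to Higgs bundles.

### Fibred ends

Let $\pi:\bar N\to\mathbb D$ be a smooth family of compact connected curves $\Sigma_u$ over a disc. Put $D=\Sigma_0$ and $N=\bar N\setminus D$. Fix $\beta\ge0$ and write
$$u=e^{-\zeta},\qquad \zeta=t+i\theta,\qquad r=e^{\beta t}.$$
A Kähler form $\omega$ makes $N$ a *fibred end* if, in local holomorphic coordinates $(z,u)$ on $\bar N$,
$$\omega\asymp i\,dz\wedge d\bar z+r^2\,i\,d\zeta\wedge d\bar\zeta,\qquad \omega_{z\bar\zeta}=O(1),\tag{1}$$
and each derivative of $\omega$ is uniformly bounded in the unit-size charts $(z,\,r(\zeta_0)(\zeta-\zeta_0))$.

A connected Kähler surface $X$ *has fibred ends* if, outside a compact set, it is a finite nonempty disjoint union of quotients $N/\Gamma$. Here $\Gamma$ is a finite group acting on $\bar N$, preserving $\omega$, and acting faithfully on $\mathbb D$ by rotations. Adding the curves $D/\Gamma$ gives a compact orbifold $\bar X$. Sheaves on $\bar X$ are understood equivariantly. For $\Sigma\times\mathbb C$ we have $\beta=1$ and $\bar X=\Sigma\times\mathbb P^1$.

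For Hermitian metrics, write $h\sim h'$ if $e^{-Ct}h\le h'\le e^{Ct}h$. Write $h\approx h'$ if this holds with $o(t)$ in place of $Ct$. *Polynomially bounded* means $O(e^{Ct})$.

### Good parabolic bundles

A *parabolic bundle* $\mathcal E_*$ extending a bundle $E$ on $N$ is a decreasing family of locally free extensions $\mathcal E_a$, $a\in\mathbb R$, locally of the form
$$\mathcal E_a=\bigoplus_i\mathcal O\,u^{\lceil a-\alpha_i\rceil}e_i,\qquad \alpha_i\in[0,1).$$
Put $\mathrm{Gr}_a=\mathcal E_a/\mathcal E_{>a}$ and $E_\infty=\bigoplus_{0\le a<1}\mathrm{Gr}_a$, a bundle on $D$. A metric is *adapted* if it is locally $\approx$ to the metric in which the $u^{-\alpha_i}e_i$ are orthonormal. Such a metric determines $\mathcal E_*$, because $\mathcal E_a$ consists of the sections of norm at most $e^{-at+o(t)}$.

Let $\mathcal R$ be the ring of convergent power series in finitely many real powers $u^b$, $b>0$. It is a valuation ring, and $\mathcal R/u^a$ consists of finite sums $\sum_{0\le b<a}c_bu^b$. The transition matrices between the frames $(u^{-\alpha_i}e_i)$ involve only nonnegative powers of $u$. They therefore define a bundle $\mathbb E/u^a$ on the thickened curve $\bar N\times_{\mathbb D}\operatorname{Spec}(\mathcal R/u^a)$, whose reduction is $E_\infty$.

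**Definition.** $\mathcal E_*$ is *good* if

1. $E_\infty$ is semistable of degree zero, and
2. for $0<a<\beta$, every subbundle of $\mathbb E/u^a$ whose reduction has degree zero is a direct summand.

For a cylindrical end ($\beta=0$) the second condition is empty.

Let $L$ be a line bundle on $\bar X$ of degree zero on every curve at infinity. Choose a smooth metric that is flat along the fibres near infinity, and put $\deg L=\int_Xc_1(L)\wedge\omega$. The integral converges by (1), and §5 shows that it does not depend on the metric. Define
$$\operatorname{pdeg}\mathcal E_*=\deg\det\mathcal E_0+\sum_{\text{ends}}\frac{\operatorname{area}(\Sigma_u)}{|\Gamma|}\sum_i\alpha_i .$$

Suppose $\mathcal E_*$ is good. A *test subsheaf* is a saturated subsheaf $\mathcal U\subset\mathcal E_0$ of degree zero on every curve at infinity. Its induced graded pieces have nonpositive degrees with sum zero. They are therefore subbundles of the $\mathrm{Gr}_a$, so near infinity $\mathcal U$ is locally spanned by part of a frame $(e_i)$ as above. We call $\mathcal E_*$ *stable* if $\operatorname{pdeg}\mathcal E_*=0$ and $\operatorname{pdeg}\mathcal U_*<0$ for all proper nonzero test subsheaves.

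### Results

An *instanton* is a unitary anti-self-dual connection, that is, a Hermitian holomorphic bundle with $\Lambda F=0$. More generally, call $(E,h)$ *admissible* on $N$ if $F$ and each of its covariant derivatives are bounded, $F\in L^2$, and $\Lambda F\in L^1$. Finite-energy instantons are admissible by Uhlenbeck's $\varepsilon$-regularity theorem [DK].

**Theorem A.** *Every admissible metric on a fibred end is adapted to a unique parabolic extension, and this extension is good. Conversely, every good parabolic bundle carries an adapted finite-energy instanton near infinity.*

**Theorem B.** *Let $X$ have fibred ends. The extension of Theorem A is a bijection from gauge equivalence classes of irreducible finite-energy instantons on $X$ to isomorphism classes of good stable parabolic bundles on $\bar X$. Reducible instantons correspond to direct sums. Moreover*
$$\int_X|F|^2=-8\pi^2\int_{\bar X}\operatorname{ch}_2(\mathcal E_0),$$
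*and on an end with $\beta>0$ we have $\int_{r\ge R}|F|^2=O(R^{-\epsilon})$ for some $\epsilon>0$.*

**Corollary C.** *Theorem B applies to $\Sigma\times\mathbb C$, to $\Sigma\times S^1\times\mathbb R$, and to every ALG and ALH gravitational instanton. On $\Sigma\times\mathbb C$:*

1. *A bundle on $\Sigma\times\mathbb P^1$ with zero weights is good if and only if its restriction to $\Sigma\times\{\infty\}$ is polystable of degree zero.*
2. *Every holomorphic map from $\mathbb P^1$ to the moduli space of semistable degree zero bundles on $\Sigma$ that meets the stable locus is induced by a finite-energy instanton.*

Ends of type ALF, ALG\* and ALH\* are not treated here.

Section 3 constructs approximate solutions by alternately rescaling and taking slices, in the spirit of Kirwan's partial desingularization [K]. Section 4 extends $E$ without first proving any decay rate for the curvature. It encodes $E$ as a module over a free algebra, following ideas of Van den Bergh [V] and Álvarez-Cónsul–King [AK], and uses the radical of this module to produce sections of polynomial growth.

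## 2. Analytic tools

Statements on $N$ are meant near infinity, and we shrink $\mathbb D$ freely. A *base change* is a substitution $u=v^m$. It preserves all hypotheses, with $\beta$ replaced by $m\beta$.

Since $\omega$ is closed, $i\partial\bar\partial\,\pi_*(f\omega)=\pi_*(i\partial\bar\partial f\wedge\omega)$. Since $t$ is pluriharmonic, $\Delta\phi(t)=\phi''|\nabla t|^2$, where $|\nabla t|\asymp r^{-1}$. We use the inequality [S, Lemma 3.1]
$$\Delta\log\operatorname{tr}(h_0^{-1}h)\ge-C(|\Lambda F_h|+|\Lambda F_{h_0}|).\tag{2}$$
The Dirichlet problem for $\Lambda F=0$ has a unique solution on a compact Kähler manifold with boundary [D]. Local $C^0$ bounds on solutions give local bounds on all derivatives [BS].

A metric on $E\to N$ is a *model* if its curvature is bounded with all derivatives and
$$F_{z\bar z}=O(r^{-2}t^{-2}),\qquad F_{z\bar\zeta},\ F_{\zeta\bar\zeta}=O(t^{-2}),$$
with $F_{z\bar\zeta}=O(e^{-\epsilon t})$ when $\beta>0$. By (1), a model is admissible and satisfies $|\Lambda F|=O(r^{-2}t^{-2})$.

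Call a function on the half-cylinder $\mathbb D^*$ *tame* if it is polynomially bounded and integrable for $dt\,d\theta$.

**Lemma 1.**

(a) *If $\kappa$ is tame, its Green potential $\Phi_\kappa$, which solves $\Delta\Phi_\kappa=-\kappa$, is $o(t)$.*

(b) *Suppose $f\le Ct$, $f\not\equiv-\infty$, and $\Delta f=\nu+\kappa$, with $\nu$ a positive measure and $\kappa$ tame. Then $\nu$ has finite mass near infinity. If $\nu$ has polynomially bounded density there, then $f=ct+o(t)$.*

(c) *A Hermitian holomorphic bundle on $\mathbb D^*$ with tame curvature has a flat metric $\approx$ to the given one.*

*Proof.* (a) The Dirichlet Green function is at most $C(1+\min(t,t')+\log^+|\zeta-\zeta'|^{-1})$. The first two terms contribute $o(t)$ by dominated convergence. For the third, split the integral at distance $e^{-C't}$ with $C'$ large. The inner part tends to zero, and the outer part is at most $C't\int_{t'\ge t-1}|\kappa|=o(t)$.

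(b) The circle averages of $f+\Phi_\kappa$ are convex in $t$ and grow at most linearly, so $\nu$ has finite mass. In the second case $\Delta f$ is tame. Then $f$ differs by $o(t)$ from a harmonic function that is at most $C't$. By Bôcher's theorem such a function is $ct+O(1)$.

(c) Solve the Dirichlet problem for flat metrics on annuli $t_0\le t\le T$. By (2), their distance from the given metric is at most $C(1+\Phi_{|F|})$. Let $T\to\infty$. ∎

**Lemma 2.** *Let $E$ be admissible.*

(a) *A saturated subsheaf $U$ with $L^2$ second fundamental form is a subbundle near infinity. Its second fundamental form is bounded with all derivatives, so $U$ and $E/U$ are admissible.*

(b) *A nonzero polynomially bounded holomorphic section $f$ has no zeros near infinity and satisfies $\log|f|=ct+o(t)$. The line it spans has $L^2$ second fundamental form.*

*Proof.* Let $L\subset E$ be an invertible subsheaf with local generator $f$. By the Poincaré–Lelong formula,
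$$\lambda_L=\big(i\partial\bar\partial\log|f|^2+|f|^{-2}\langle iFf,f\rangle\big)\wedge\omega$$
is a positive measure. Up to constants, it is the squared norm of the second fundamental form plus the area measure of the zero divisor. We claim that if $\lambda_L$ is finite, then near infinity $L$ is a subbundle whose second fundamental form is bounded with all derivatives.

First let $f_j$ be holomorphic maps from the unit ball of $\mathbb C^2$ to $\mathbb C^n$ such that the mass of $\Delta\log|f_j|$ tends to zero. The positive currents $i\partial\bar\partial\log|f_j|$ then tend to zero. Subtracting the Newtonian potential, which tends to zero in $L^1$, leaves a harmonic function whose complex Hessian tends to zero locally smoothly. So on a smaller ball $\log|f_j|=\operatorname{Re}g_j+v_j$, with $g_j$ holomorphic and $v_j\to0$ in $L^1$. As $v_j$ is subharmonic, the maps $e^{-g_j}f_j$ are locally bounded. Every limit has norm one and is therefore constant. Thus, if the mass is small enough, some $e^{-g}f$ is within $1/2$ of a constant unit vector on a fixed smaller ball.

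On balls of a fixed small radius, $E$ has holomorphic frames in which $h$, $h^{-1}$ and their derivatives are uniformly bounded [DK, §2.2]. In such a frame, the mass of $\Delta\log|f|_{\rm Eucl}$ on a ball $B_\rho$, rescaled to unit size, is at most $C\rho^{-2}\lambda_L(B_\rho)+C\rho^2$. Fix $\rho$ small and then take $t$ large. Cauchy's estimates prove the claim.

For (a), apply the claim to $\det U\subset\bigwedge^kE$.

For (b), Lemma 1(b) applied to $\pi_*(\log|f|^2\,\omega)$ shows that $\lambda_{\mathcal Of}$ is finite. By the claim, $f$ has no zeros and $\partial\bar\partial\log|f|$ is bounded. Hence $\log|f|$ is within $O(1)$ of its fibre average. That average is $ct+o(t)$, again by Lemma 1(b). ∎

We next recall the Bott–Chern identities, which are used with cutoffs in [S] and [M2]. Let $h_\tau=h_0e^{\tau s}$ and $h=h_1$, and put
$$q=\int_0^1i\operatorname{tr}(\partial_{h_\tau}s\wedge\bar\partial s)\,d\tau\ \ge0,\qquad \mathcal D(\zeta)=\int_{\Sigma_u}\int_0^1\operatorname{tr}(s\,iF_{h_\tau})\,d\tau .$$
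From $\frac d{d\tau}F_{h_\tau}=\bar\partial\partial_{h_\tau}s$ we obtain
$$q=\tfrac12i\partial\bar\partial|s|^2+\operatorname{tr}(s\,iF_h)-\operatorname{tr}(s\,iF_{h_0}),\tag{3}$$
$$\Big|\int\chi\,(\operatorname{tr}F_h^2-\operatorname{tr}F_{h_0}^2)\Big|\le C\int|\chi''|\,|\mathcal D|\,dt\,d\theta\tag{4}$$
for compactly supported $\chi=\chi(t)$. The function $\tau\mapsto\int_{\Sigma_u}\operatorname{tr}(s\,iF_{h_\tau})$ is nondecreasing, with total increase $\int_{\Sigma_u}q$. Hence
$$|\mathcal D|\le\int_{\Sigma_u}\big(|s||F_{h_0}|+q\big),\qquad |\mathcal D|\le\max_{\tau=0,1}\int_{\Sigma_u}|s||F_{h_\tau}|,\tag{5}$$
where the curvatures are restricted to the fibre.

**Lemma 3.** *Let $h_0$ be a model, and let $h\sim h_0$ satisfy $\Lambda F_h\in L^1$.*

(a) *On a sequence of fibres tending to infinity, there are $h$-unitary connections $A'$ with $\|A'-A_h\|_{L^2}\le Cr^{-1}$ and $|F_{A'}|\le Cr^{-2}$.*

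(b) *If $\Lambda F_h=0$, then $F_h\in L^2$. If also $\beta>0$, then $\int_{t\ge T}|F_h|^2=O(e^{-\epsilon T})$.*

*Proof.* We have $|s|\le Ct$. Integrate (3) against $\chi\omega$, where $\chi$ is supported in $[T/2,3T]$, equals one on $[T,2T]$, and has $\chi''=O(T^{-2})$. Since $\omega\ge c\,r^2\,i\,d\zeta\wedge d\bar\zeta$, we get
$$\int_{T\le t\le2T}r^2\Big(\int_{\Sigma_u}q\Big)dt\,d\theta\le CT.\tag{6}$$
So $\int_{\Sigma_u}q\le Cr^{-2}$ on a sequence of fibres. Take $A'=e^{-s/2}\circ A_{h_0}\circ e^{s/2}$. Then (a) follows from
$$|e^{-s/2}\bar\partial e^{s/2}|_h\le\tfrac12\int_0^1|\bar\partial s|_{h_\tau}d\tau.$$

By (5) and (6), $\int_{T\le t\le 2T}|\mathcal D|\le CTe^{-2\beta T}$. A transition of $\chi$ across $[T,2T]$ therefore contributes $O(T^{-1}e^{-2\beta T})$ to (4). For an instanton, $\operatorname{tr}F_h^2=|F_h|^2\,d\mathrm{vol}$. Both assertions of (b) now follow from the same assertions for $h_0$. ∎

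## 3. Construction of models

### 3.1 A finite-dimensional lemma

We work on the universal cover, so $\theta\in\mathbb R$. A smooth map $f(\zeta,x)$ is *regular* if, for some limit $f_\infty(x)$ and some $\epsilon>0$, the difference $f-f_\infty$ and each of its derivatives are $O(e^{-\epsilon t})$, locally uniformly in $x$. Composition and the implicit function theorem preserve regularity.

An *arc* is a map given by a convergent series in finitely many powers $u^b$, $b>0$. Its constant term is written $x(\infty)$. Holomorphic maps take arcs to arcs and preserve congruences modulo $u^a$.

Let $K$ be a compact Lie group with an invariant inner product, and put $G=K^{\mathbb C}$. Let $Y$ be a unitary representation. Define $m:Y\to i\mathfrak k$ by $\langle m(x),\xi\rangle=\langle\xi x,x\rangle$. Write $G(\mathcal R)$ for the group of arcs in $G$.

Fix $\ell>0$. Let $\gamma$ be an isometric automorphism of $K$ together with a compatible unitary operator on $Y$. Call $f$ *periodic* if $f(\zeta+i\ell)=\gamma f(\zeta)$. Let $\mu(\zeta,x)\in i\mathfrak k$ be regular near $x=0$, and assume:

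* **(M1)** $\mu$ is $K$-equivariant, and $\mu(\zeta+i\ell,\gamma x)=\gamma\mu(\zeta,x)$.
* **(M2)** $\langle\mu(\zeta,x),\xi\rangle=0$ whenever $\xi\in i\mathfrak k$ and $\xi x=0$.
* **(M3)** $\mu_\infty(x)=m(x)+O(|x|^3)$.

Call an arc $x$ in $Y$ *$\beta$-good* if the following holds for all $0<a<\beta$, $x'\in G(\mathcal R)x$ and $\xi\in i\mathfrak k$. If the part of $x'$ of negative $\xi$-weight vanishes modulo $u^a$, then the part of weight zero lies in $G(\mathcal R)x$ modulo $u^a$.

**Lemma 4.** *Let $\beta>0$, and let $x$ be a periodic arc with $x(\infty)=0$.*

(a) *If $x$ is $\beta$-good, there is a periodic map $g=g_1t^{-\xi}g_2$ to $G$ such that $gx$ is regular with limit $0$ and*
$$\mu(\zeta,gx)=O(e^{-2\beta t}t^{-2}).$$
*Here $g_1$ is regular with limit $1$, $\xi\in i\mathfrak k$, and $g_2\in G(\mathcal R)$.*

(b) *If $\gamma=1$ and $\ell\in2\pi\mathbb Z$, the same holds without goodness, provided we replace $\ell$ by a multiple and allow $g_2$ to be meromorphic in a root of $u$.*

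*Proof.* (a) We use induction on $K$. This is legitimate because descending chains of compact Lie groups terminate.

*Rescaling.* Write $x=x^K+u^by$, where $x^K$ is the invariant part and $y$ is an arc in $Y_1=(Y^K)^\perp$. Take $b\in(0,\beta]$ as large as possible.

The function $\langle\mu(\zeta,\cdot),\xi\rangle$ is invariant under the torus generated by $i\xi$. By (M2) it vanishes on the fixed space of that torus, so its differential also vanishes there. Thus $\mu$ vanishes to second order along $Y^K$. By Taylor's formula and (M3),
$$\tilde\mu(\zeta,v)=e^{2bt}\mu(\zeta,x^K(\zeta)+u^bv)$$
is regular on $Y_1$, with limit $m(e^{-ib\theta}v)=m(v)$. Replace $\gamma$ on $Y_1$ by $e^{ib\ell}\gamma$. Then $\tilde\mu$ satisfies (M1) and (M2), the arc $y$ is periodic, and $\gamma$ fixes $y(\infty)$.

Apply the Hilbert–Mumford and Kempf–Ness theorems [MFK] to the action of $H=(K^\gamma)^{\mathbb C}$ on $Y_1^\gamma$. On this space $m$ takes values in $i\mathfrak k^\gamma$. We obtain $g_0\in H$ and $\xi\in i\mathfrak k^\gamma$ such that
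$$y_0=\lim_{t\to\infty}t^{-\xi}g_0y(\infty)$$
exists and $m(y_0)=0$.

If $b=\beta$, scale $\xi$ so that $t^{-\xi}g_0y=y_0+O(t^{-2})$. Then $g=t^{-\xi}g_0$ works.

*Slicing.* Suppose $b<\beta$. Then $y(\infty)\ne0$ and $y$ is $(\beta-b)$-good. Taking $a$ small in the definition gives $y_0\in Gy(\infty)$, so this orbit is closed. Its $\gamma$-fixed locus has tangent space $\mathfrak g^\gamma v$ at each point $v$. The $H$-orbits in that locus are therefore open, and hence closed. After acting by a constant element of $H$, we may assume $y(\infty)=y_0$.

Let $K'$ be the stabilizer of $y_0$, a proper subgroup of $K$. Since $m(y_0)=0$, the stabilizer in $G$ is $G'=K'^{\mathbb C}$. Let $Y'$ be the orthogonal complement of $\mathfrak gy_0$ in $Y_1$. The map
$$\mathfrak g'^\perp\times Y'\to Y_1,\qquad(\eta,v)\mapsto e^\eta(y_0+v)\tag{7}$$
is a local biholomorphism. So $y=e^\eta(y_0+x')$ for periodic arcs $\eta,x'$ with zero constant term.

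We claim that $x'$ is $(\beta-b)$-good for $G'$. Let $v_1,v_2$ be arcs in $Y'$ with zero constant term, and suppose $k(y_0+v_1)\equiv y_0+v_2$ modulo $u^a$, with $k\in G(\mathcal R)$. Then $k(\infty)\in G'$. So $k=e^{\eta'}k'$, with $k'\in G'(\mathcal R)$ and $\eta'$ an arc in $\mathfrak g'^\perp$ with zero constant term. Inverting (7) gives $k'v_1\equiv v_2$. Thus $G$-equivalence in the slice modulo $u^a$ implies $G'$-equivalence, which proves the claim.

Now solve
$$\mu'(\zeta,v):=\tilde\mu\big(\zeta,e^{s(\zeta,v)}(y_0+v)\big)\in i\mathfrak k',\qquad s\in i\mathfrak k'^\perp .$$
The linearization in $s$ has quadratic form $2|sy_0|^2>0$. So there is a unique small solution, and it is regular and equivariant. Thus $\mu'$ satisfies (M1). If $\xi\in i\mathfrak k'$ kills $v$, then it commutes with $s(\zeta,v)$, which gives (M2).

For $v\in Y'$ we have $m(y_0+v)=m(v)$, so $s_\infty(v)=O(|v|^2)$. Also $\langle m(y_0+w),\xi\rangle=\langle\xi w,w\rangle$ for all $w\in Y_1$ and $\xi\in i\mathfrak k'$. Together these give (M3).

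Induction, applied to $(K',Y',\mu',x',\beta-b)$, gives a map $g'$. Take $g=e^{s(\zeta,g'x')}g'e^{-\eta}$.

(b) Increase $\beta$ so that it is rational. Goodness was used only to make the orbit of $y(\infty)$ closed when $b<\beta$. We now arrange this at each stage by a meromorphic transformation.

Put $x_1=x-x^K$. If all homogeneous invariants of positive degree vanish on $x_1$, the Hilbert–Mumford theorem over the field of Puiseux series moves $x_1$ into $u^\beta\mathcal R\otimes Y_1$. Otherwise let $b>0$ be the minimum of $\operatorname{ord}f(x_1)/\deg f$ over homogeneous generators $f$ of the invariants. The invariants of $u^{-b}x_1$ then have finite limits, not all zero.

We use semistable reduction [AHH, Appendix A]. It says that a meromorphic arc whose invariants are regular can be moved, by a meromorphic element of $G$ after base change, to a regular arc whose limit has closed orbit. So we may assume that $x_1=u^by$, where $y(\infty)\ne0$ has closed orbit.

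In both cases we continue as in (a), enlarging $\ell$ to keep $\gamma=1$. ∎

### 3.2 Application to bundles

Choose a $\Gamma$-equivariant smooth trivialization $\bar N\cong D\times\mathbb D$ in which each $\{z\}\times\mathbb D$ is a holomorphic disc. To obtain one, embed the family equivariantly in $\mathbb P^k\times\mathbb D$ and intersect it with the hyperplane through $z$ orthogonal to $T_zD$. The complex structure of $\Sigma_u$ is then given by a Beltrami form $\varphi(u)$, holomorphic in $u$, with $\varphi(0)=0$.

Using a partition of unity on $D$ and averaging over $\Gamma$, lift each $\mathrm{Gr}_\alpha$ smoothly to $\mathcal E_\alpha$, holomorphically along the discs. Multiply these lifts by $u^{-\alpha}$. On the universal cover of $\mathbb D^*$, this identifies $E$ with the pullback of $E_\infty$. The holomorphic structure becomes
$$\partial_{\bar\zeta},\qquad \nabla^{0,1}-\varphi(u)\nabla^{1,0}+x(\zeta),\tag{8}$$
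where $\nabla$ is a fixed connection on $E_\infty$ and $x$ is an arc in $\Omega^{0,1}(D,\operatorname{End}E_\infty)$.

Constant metrics are adapted. Modulo $u^a$, the second operator in (8) is the Dolbeault operator of $\mathbb E/u^a$. The deck transformation is $\zeta\mapsto\zeta+2\pi i/|\Gamma|$, together with an automorphism $\gamma$ of $(D,E_\infty)$ that generates a relatively compact group.

**Proposition 5.**

(a) *A good parabolic bundle has an adapted model metric, which can be chosen $\Gamma$-invariant.*

(b) *Let $\mathcal E$ be a bundle on $\bar N$ whose restriction to $D$ is semistable of degree zero. After base change, it has a model metric $\sim$ to a smooth metric.*

*Proof.* (a) Suppose first that $\beta=0$. Split the socle filtration of $E_\infty$ smoothly and $\gamma$-invariantly. Give its polystable quotients invariant flat metrics, by the Narasimhan–Seshadri theorem, and let $\nabla$ be the resulting flat connection. Then $x(\infty)$ is strictly triangular. Conjugating (8) by $t^{-\xi}$, for a suitable block-scalar $\xi$, makes $x$ and its derivatives $O(t^{-2})$. This gives a model.

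Suppose $\beta>0$. Goodness for small $a$ implies that $E_\infty$ is polystable. Let $\nabla$ be the connection of a $\gamma$-invariant flat metric. Let $K$ be its group of parallel unitary automorphisms, and let $Y$ be the space of harmonic $(0,1)$-forms with values in $\operatorname{End}E_\infty$.

The slicing step of Lemma 4 applies to the complex gauge group in Hölder spaces. It is the usual Kuranishi slice, with $u$ as a holomorphic parameter. It moves $x$ to a periodic arc in $Y$.

This arc is $\beta$-good. Indeed, if the negative-weight part for $\xi$ vanishes modulo $u^a$, the eigenbundles of $\xi$ define a filtration of $\mathbb E/u^a$ by subbundles of degree zero. The filtration splits by hypothesis. So the arc is gauge equivalent to its weight-zero part modulo $u^a$. The argument following (7) shows that the equivalence can be taken in $G(\mathcal R)$.

Fix an invariant area form $\omega_D$ on $D$. For small $v\in Y$, let $A(u,v)$ be the unitary connection on $\Sigma_u$ defined by (8) with $x=v$. Solve
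$$\mu(\zeta,v):=iF\big(e^{s}\cdot A(u,v)\big)/\omega_D\in i\mathfrak k,\qquad s=s^*\perp i\mathfrak k .$$
The linearization in $s$ is the Laplacian, so $s$ depends smoothly and equivariantly on $(u,v)$. This gives (M1).

If $\xi$ kills $v$, its eigenbundles are parallel for the new connection. They have degree zero, which gives (M2).

At $u=0$, the curvature of $\nabla+v-v^*$ is quadratic in $v$, because $v$ is harmonic. Its projection to $i\mathfrak k$ is $m(v)$, for a suitably normalized $L^2$ metric on $Y$. Hence $s=O(|v|^2)$. Since $\nabla$-exact forms project to zero, (M3) follows.

Apply Lemma 4(a), followed by the gauge transformation $e^{s}$. The operators (8) become
$$\partial_{\bar\zeta}+\frac{\xi}{2t}+O(e^{-\epsilon t}),\qquad\nabla^{0,1}+O(e^{-\epsilon t}),$$
with all derivatives, and the fibre curvature is $O(r^{-2}t^{-2})$. As $\xi$ is parallel, the constant metric is a model for these operators. The total gauge transformation is periodic, and it and its inverse are $O(t^C)$. Pulling the metric back proves (a).

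(b) Give the steps of a Jordan–Hölder filtration of $\mathcal E|_D$ distinct rational weights, so that $E_\infty$ is polystable. Repeat the argument, using Lemma 4(b). ∎

## 4. Proof of Theorem A

Let $(E,h)$ be admissible of rank $n$.

### Step 1. Removing the fibrewise cohomology

Since $F\in L^2$ and $\nabla F$ is bounded, $|F|\to0$. The restrictions of the connection to the fibres are therefore precompact in $C^\infty$ modulo gauge, with flat limits. Fix one limit $E'$, attained along a sequence $u_j\to0$.

The bundle $E'$ is semistable. By Faltings' theorem [F], there is a bundle $P\neq0$ on $D$ with $H^0(E'\otimes P)=H^1(E'\otimes P)=0$. Extend $P$ to $\bar N$. This is possible because $P$ is described by a single transition matrix on a small annulus.

Let $T_\pi$ be the relative tangent bundle. The form
$$\vartheta=c_1(P)+\tfrac12(\operatorname{rk}P)\,c_1(T_\pi)$$
has fibre integral zero. Choose smooth metrics on $P$ and $T_\pi$ over $\bar N$ for which it vanishes on each fibre. Then $\vartheta\in L^2(N,\omega)$.

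Let $f(u)=\log\det(\bar\partial^*\bar\partial)$, where $\det$ is the zeta-regularized determinant for $(E\otimes P)|_{\Sigma_u}$, taken to be zero if there is a kernel. The curvature formula for the Quillen metric [BGS, Theorem 0.1] says that $\frac i{2\pi}\partial\bar\partial f$ is the divisor of the determinant plus, up to sign, the fibre integral of the degree four part of $\operatorname{Td}(T_\pi)\operatorname{ch}(E\otimes P)$. That part is
$$(\operatorname{rk}P)\operatorname{ch}_2(E,h)+c_1(E,h)\wedge\vartheta+(\text{a smooth form on }\bar N).$$
Its fibre integral is tame.

By precompactness, $f\le C$ and the least eigenvalue of $\bar\partial^*\bar\partial$ is at least $ce^f$. Also $f(u_j)$ is bounded. Lemma 1(b) shows that the determinant has finitely many zeros near infinity and that $f=o(t)$. So $E\otimes P$ has no cohomology on fibres near infinity, and
$$\|\bar\partial^{-1}\|\le e^{o(t)}.\tag{9}$$
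By elliptic estimates this also holds in the supremum norm.

### Step 2. Passing to modules

Choose a finite map $p:\bar N\to\mathbb P^1\times\mathbb D$ over $\mathbb D$. Put
$$M=P\otimes p^*\mathcal O(1),\qquad \mathcal A=p_*\mathcal End(M),\qquad V=\pi_*(E\otimes M),$$
and give $V$ the $L^2$ metric. On each fibre, $p_*(E\otimes P)$ has no cohomology, so it is a sum of copies of $\mathcal O(-1)$. Hence $p_*(E\otimes M)=V\boxtimes\mathcal O_{\mathbb P^1}$.

This identification distorts local supremum norms by at most $e^{o(t)}$, after shrinking the domain. To see this, let $\sigma$ be a holomorphic section of $(E\otimes M)|_{\Sigma_u}$ over the preimage of a small disc about $c\in\mathbb P^1$. Let $\chi$ be a cutoff on that disc, and view $p-c$ as a section of $p^*\mathcal O(1)$. The value in $V_u$ of $\sigma$ at $c$ is
$$\chi\sigma-(p-c)\,\bar\partial^{-1}\big((p-c)^{-1}\sigma\,\bar\partial\chi\big),$$
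which (9) controls. The inverse is evaluation, which is bounded. We conclude:

* **(V1)** The metric on $E\otimes M$ is $\approx$ to the quotient metric from $\pi^*V$.
* **(V2)** For a regular value $c$ of $p|_D$, the metric on $V$ is $\approx$ to the direct sum of the metrics of $E\otimes M$ on the discs making up $p^{-1}(\{c\}\times\mathbb D^*)$.
* **(V3)** Local sections of $\mathcal A$ act on $V\boxtimes\mathcal O$ with norm at most $e^{o(t)}$.

Let $l_1,\dots,l_k$ be a basis of the direct image of $\mathcal A^*$ on $\mathbb D$. The action of $\mathcal A$ has the form $\sum l_i\otimes X_i$, where the $X_i$ are holomorphic endomorphisms of $V$. The $l_i$ remain linearly independent at $u=0$, so (V3) gives $|X_i|\le e^{o(t)}$. The module axioms are polynomial relations among the $X_i$ with coefficients in $\mathbb C\{u\}$.

By Morita equivalence, $\mathcal F\mapsto p_*(\mathcal F\otimes M)$ identifies coherent sheaves on $\bar N$ with coherent $\mathcal A$-modules. It preserves and reflects local freeness. So any matrices over $\mathbb C\{u\}$ satisfying the module relations define a bundle $\mathcal F$ on $\bar N$ with $H^*((\mathcal F\otimes P)|_D)=0$. By Riemann–Roch, this vanishing forces $\mathcal F|_D$ to be semistable of degree zero.

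### Step 3. A meromorphic extension

**Claim.** *After base change, $E$ extends to a bundle on $\bar N$ that is semistable of degree zero on $D$, and $h\sim$ a smooth metric on it.*

It suffices to find a holomorphic frame of $V$ in which the metric is $\sim$ to the standard one. Indeed, the germs of norm at most $e^{o(t)}$ then form a $\mathbb C\{u\}$-lattice preserved by the $X_i$, and Step 2 and (V1) give the claim. We argue by induction on $n$.

*The simple constituents.* Let $\mathbb K=\mathbb C\{u\}[u^{-1}]$. Let $\mathbb L\supset\mathbb K$ be the field of germs of meromorphic functions on punctured discs, with essential singularities allowed. The free algebra $\mathfrak B=\mathbb K\langle X_1,\dots,X_k\rangle$ acts on the space $V_{\mathbb L}$ of such germs of sections of $V$.

The trace of every word in the $X_i$ is $O(e^{o(t)})$, so it lies in $\mathbb C\{u\}$. By the Nullstellensatz there is a representation over $\overline{\mathbb K}$ with the same traces. Traces determine the semisimplification, and $\overline{\mathbb K}$ is the field of convergent Puiseux series. So, after base change, the composition factors of $V_{\mathbb L}$ come from pairwise non-isomorphic, absolutely simple representations $\sigma_j:\mathfrak B\to M_{d_j}(\mathbb K)$.

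The eigenvalues of every word are integral over $\mathbb C\{u\}$, so its trace in $\sigma_j$ is integral too. Nondegeneracy of the trace form then shows that the $\mathbb C\{u\}$-algebra generated by the $\sigma_j(X_i)$ is a finite module. It therefore preserves a lattice. By Step 2, $\sigma_j$ defines a bundle $S_j$ on $\bar N$, semistable of degree zero on $D$. After a further base change, give each $S_j$ a model metric by Proposition 5(b).

*A polynomially bounded map $S_j\to E$.* Consider the bundles on $\mathbb D^*$
$$W_j=\pi_*\mathcal Hom(S_j,E),\qquad W_i'=\pi_*\mathcal Hom(E,S_i),$$
with their $L^2$ metrics for $\omega$. They are the bundles of module maps $\sigma_j\to V$ and $V\to\sigma_i$. By (V1), their metrics are $\sim$ to the norms of these module maps.

Let $J=\bigcap\ker\sigma_j$. Then $\mathfrak B/J=\prod M_{d_j}(\mathbb K)$, and $J$ acts nilpotently on $V_{\mathbb L}$. Take the largest $\nu\ge0$ with $J^\nu V_{\mathbb L}\ne0$, and choose $b\in J^\nu$ that acts nontrivially. Then $b$ factors as
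$$V_{\mathbb L}\to V_{\mathbb L}/JV_{\mathbb L}=\bigoplus_i\sigma_i\otimes W_i'^*\longrightarrow\bigoplus_j\sigma_j\otimes W_j=\{v:Jv=0\}\subset V_{\mathbb L}.$$
Multiply $b$ on both sides by suitable lifts of diagonal matrix units. We may then assume
$$b=\iota\circ\Theta\circ\iota'^*,\qquad 0\ne\Theta:W_i'^*\to W_j.$$
Here $\iota:W_j\to V$ evaluates a module map on one basis vector, and $\iota':W_i'\to V^*$ takes one coordinate of a module map.

All elements of $\mathfrak B$ act with polynomially bounded norm. Using lifts of the other matrix units, we recover a module map from its image under $\iota$ or $\iota'$ with polynomial loss. Hence $\Theta$ is holomorphic and polynomially bounded.

For a local holomorphic section $\phi$ of $W_i'$, we have $\Delta|\phi|^2\ge-C(|\Lambda F_E|+|\Lambda F_{S_i}|)|\phi|^2$ on $N$. Integrate over the fibres and use $\sup_{\Sigma_u}|\phi|\le C\|\phi\|$. This gives $\Delta\|\phi\|^2\ge-\kappa\|\phi\|^2$ on the half-cylinder, with $\kappa$ tame and independent of $\phi$.

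So the curvature of $W_i'$ is bounded above by a tame function. The metric of $W_i'^*$, multiplied by $e^{\Phi_\kappa}$, has nonnegative curvature. Hörmander's theorem on the punctured disc gives a holomorphic section $\psi$ of $W_i'^*$, with any prescribed value at one point, such that $\int|\psi|^2e^{-Ct}<\infty$. Choose it so that $f=\Theta\psi\ne0$. By the mean value inequality on unit balls of $N$, the map $f:S_j\to E$ is polynomially bounded.

*The induction.* The map $f$ is generically injective, because $\sigma_j$ is simple over $\mathbb L$. Apply Lemma 2(b) to its top exterior power. We find that $f$ embeds $S_j$ as a subbundle near infinity, that $f^*h\sim h_{S_j}$, and that the image has $L^2$ second fundamental form. By Lemma 2(a), the quotient $Q=E/f(S_j)$ is admissible. By induction, the claim holds for $Q$.

On each disc in (V2), lift a frame of the extension of $Q$ orthogonally to $E$. The $\bar\partial$-derivatives of the lifts are polynomially bounded and take values in $S_j$. Correct them with the operator $u^{-m}\mathcal Cu^m$, where $\mathcal C$ is the Cauchy transform and $m$ is large. Together with a frame of $S_j$, this gives a holomorphic frame in which $h\sim$ the standard metric. By (V2), $V$ has such a frame too. The claim follows.

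### Step 4. The parabolic structure

By Step 3 and Proposition 5(b), after base change there is a model $h_0\sim h$. Let $e^{2\lambda_1}\ge\dots\ge e^{2\lambda_n}$ be the eigenvalues of $h_0^{-1}h$. Apply Lemma 2(b) to the identity maps
$$f_k:\big(\textstyle\bigwedge^kE,h_0\big)\to\big(\bigwedge^kE,h\big).$$
Since $|f_k|\asymp e^{\lambda_1+\dots+\lambda_k}$, we get $\lambda_i=\varrho_it+o(t)$ for constants $\varrho_i$. Grouping eigenvalues with the same rate gives a smooth splitting $E=\bigoplus E^\varrho$, orthogonal for both metrics. Let $\Pi_\varrho$ be its projections.

The derivatives $\nabla^{h_0}\Pi_\varrho$ and $\nabla^h\Pi_\varrho$ are bounded and $L^2$, each for its own metric. To see this, let $\mathrm{II}$ be the second fundamental form of the line spanned by $f_k$. The covariant derivative of $f_k^*f_k/|f_k|^2$ is $O(|\mathrm{II}|)$. If $\varrho_k>\varrho_{k+1}$, one eigenvalue of this operator tends to $1$ and the others tend to $0$. So its top eigenline has derivative $O(|\mathrm{II}|)$. That line is the Plücker line of $\bigoplus_{\varrho\ge\varrho_k}E^\varrho$. This proves the assertion for $h_0$. For $h$, use $f_kf_k^*$ instead.

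By Fubini's theorem, choose $c$ in (V2) so that these derivatives are $L^2$ on each of the corresponding discs. Work on one such disc. Write $\bar\partial=\bar\partial^\oplus+B$, with $\bar\partial^\oplus$ block diagonal and $B$ off-diagonal.

Each $(E^\varrho,\bar\partial^\oplus,h_0)$ has tame curvature. By Lemma 1(c), it has a flat metric $k^\varrho\approx h_0$. Put $k_\tau=\bigoplus e^{2\tau\varrho t}k^\varrho$, so that $k_0\approx h_0$ and $k_1\approx h$.

Fix $0<\tau<1$. Comparing each block of $B$ with its norm for $k_0$ or $k_1$, according to the sign of $\varrho-\varrho'$, gives
$$|B|_{k_\tau}\le Ce^{-\delta t}(|B|_{h_0}+|B|_h)$$
for some $\delta>0$. The last factor is $L^2$ and polynomially bounded. So, for some $q>2$ close to $2$, the $L^q$ norm of $|B|_{k_\tau}$ on $\{T\le t\le T+1\}$ decays exponentially in $T$.

The metric $k_\tau$ is flat for $\bar\partial^\oplus$. It thus has an orthogonal $\bar\partial^\oplus$-holomorphic frame with $|e_i|=e^{-a_it}$. For an integer $m$ and $m-1<\nu<m$, the operator $u^m\mathcal Cu^{-m}$ is a right inverse of $\bar\partial$. It is bounded from forms with local $L^q$ norms $O(e^{-\nu t})$ to functions that are $O(e^{-\nu t})$. So, for large $t$, a Neumann series solves
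$$(\bar\partial^\oplus+B)v_i=-Be_i,\qquad|v_i|_{k_\tau}=O(e^{-(a_i+\delta')t}),$$
with $\delta'>0$ small and generic. The frame $(e_i+v_i)$ is holomorphic. Hence $k_\tau$ is uniformly equivalent to a metric that is flat for $\bar\partial$.

Let $\tau\to1$ and use (V2). We find that for every $\epsilon>0$, the metric of $V$ is within a factor $C_\epsilon e^{\epsilon t}$ of a flat metric $k^{(\epsilon)}$.

The germs of norm at most $e^{-at+o(t)}$ form lattices $\mathcal V_a$, with $\mathcal V_{a+1}=u\mathcal V_a$. Choose a basis that splits this chain of lattices. Let $k$ be the flat metric in which this basis is orthogonal, with norms the corresponding powers of $|u|$. The growth orders for $k$ and $k^{(\epsilon)}$ differ by at most $\epsilon$. This bounds the orders of the entries of the meromorphic transition matrices between their orthogonal frames, in both directions. So $k$ and $k^{(\epsilon)}$ are within a factor $C_\epsilon e^{C\epsilon t}$ of each other. Hence the metric of $V$ is $\approx k$.

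The lattices are invariant under the Galois group of the base change. We may choose the basis to consist of eigenvectors, and multiply them by powers of the coordinate to make them invariant. So the conclusion also holds before base change.

By (V3), each $\mathcal V_a\boxtimes\mathcal O$ is an $\mathcal A$-module. It therefore equals $p_*(\mathcal E_a\otimes M)$ for a bundle $\mathcal E_a$ on $\bar N$. Each $p_*(\mathrm{Gr}_a\otimes P)$ is a sum of copies of $\mathcal O(-1)$. So $\mathrm{Gr}_a$ is locally free on $D$ and semistable of degree zero, and $\mathcal E_*$ is a parabolic bundle.

The maps $\pi^*\mathcal V_a\to\mathcal E_a\otimes M$ are surjective for all $a$. Hence the quotient of the metric $k$ is adapted, and by (V1) so is $h$.

### Step 5. Goodness

Let $0<a<\beta$, and let $\mathbb U\subset\mathbb E/u^a$ be a subbundle whose reduction $U$ has degree zero. Choose a smooth complement to $U$ in $E_\infty$. In the description (8), $\mathbb U$ is a graph over $U$. After an arc of gauge transformations, the fibre operator therefore takes the form
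$$\begin{pmatrix}\bar\partial_1&x_{12}\\x_{21}&\bar\partial_2\end{pmatrix},\qquad x_{21}\equiv0\pmod{u^a}.$$
The $h$-orthogonal projection onto $U$ is $\Pi=\begin{pmatrix}1&\eta\\0&0\end{pmatrix}$. Since $h$ is adapted, $|\eta|\le e^{o(t)}$.

Work on the fibres given by Lemma 3(a), and let $\bar\partial'$ be the $(0,1)$-part of $A'$. The Chern–Weil formula for the smooth subbundle $U$ is
$$0=2\pi\deg U=\int\operatorname{tr}(\Pi\,iF_{A'})+\|(1-\Pi)\circ\bar\partial'\circ\Pi\|^2-\|\Pi\circ\bar\partial'\circ(1-\Pi)\|^2 .$$
The first two terms on the right are at most $e^{-2at+o(t)}$, so the third is too. Hence $\|\bar\partial\Pi\|_{L^2}\le e^{-at+o(t)}$. With $L\eta=\bar\partial_1\eta-\eta\bar\partial_2$, the upper right entry gives
$$\|L\eta-x_{12}\|_{L^2}\le e^{-at+o(t)},\qquad\|\eta\|_{W^{1,2}}\le e^{o(t)}.\tag{10}$$

Now $L$ is an arc of Fredholm operators. Take a Schur complement and then a Smith normal form over $\mathcal R$. After invertible row and column operations, $L$ becomes the direct sum of an isomorphism and a finite diagonal matrix with entries $u^{c_i}$. Put $c_i=\infty$ for a zero row.

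By (10), the corresponding components of $x_{12}$ have order at least $\min(c_i,a)$. Therefore $L\eta\equiv x_{12}\pmod{u^a}$ has a solution that is an arc. It defines a holomorphic projection of $\mathbb E/u^a$ onto $\mathbb U$. So $\mathcal E_*$ is good.

### Step 6. The converse

Let $\mathcal E_*$ be good, and let $h_0$ be the model from Proposition 5(a). Solve $\Lambda F_{h_T}=0$ on $\{t_0\le t\le T\}$ with boundary values $h_0$. Since $-\Delta\log t\asymp r^{-2}t^{-2}$, inequality (2) and the maximum principle give $t^{-C}h_0\le h_T\le t^Ch_0$.

A subsequence converges to an adapted instanton, which is $\Gamma$-invariant if $h_0$ is. It has finite energy by Lemma 3(b). This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Let $\chi_T$ equal one on the compact part and on $\{t\le T\}$, vanish on $\{t\ge2T\}$, and satisfy $\chi_T''=O(T^{-2})$.

**Degrees.** Suppose $\psi=2\alpha t+o(t)$ on an end. Integration by parts shows that this end contributes $\alpha\operatorname{area}(\Sigma_u)/|\Gamma|$ to
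$$\lim_{T\to\infty}\int_X\chi_T\,\tfrac i{2\pi}\partial\bar\partial\psi\wedge\omega.$$
In particular, $\deg L$ is well defined.

Let $h$ be adapted to a good $\mathcal E_*$, with $\Lambda F_h$ compactly supported. The induced metric on a test subsheaf $\mathcal U$ is adapted. Apply the preceding computation to $\det\mathcal U$ and use the Chern–Weil formula [S, Lemma 3.2]. With $\Pi$ the orthogonal projection onto $\mathcal U$, we obtain
$$2\pi\operatorname{pdeg}\mathcal U_*=\int_X\big(\operatorname{tr}(\Pi\,i\Lambda F_h)-|\bar\partial\Pi|^2\big).\tag{11}$$

**Stability.** For an instanton, (11) gives $\operatorname{pdeg}\mathcal E_*=0$ and $\operatorname{pdeg}\mathcal U_*\le0$, with equality only if $\Pi$ is parallel. So irreducible instantons give stable bundles. A reducible instanton gives a direct sum, which is not stable.

**Uniqueness.** Let $h,h'$ be instanton metrics adapted to the same $\mathcal E_*$. The function $\log\operatorname{tr}(h^{-1}h')$ is subharmonic and $o(t)$. Comparison with the harmonic functions $\epsilon t$ shows that it attains its maximum, so it is constant.

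Put $b=h^{-1}h'$. Then $\Delta\operatorname{tr}b$ is a positive multiple of $|(\bar\partial b)b^{-1/2}|^2$ [S, Lemma 3.1]. So $b$ is holomorphic and self-adjoint, hence parallel. The two connections coincide.

**Existence.** We use the following theorem of Mochizuki [M2, Theorem 1.2]. Suppose that $X$ has a positive integrable function $\phi$ such that:

* every bounded $f\ge0$ with $\Delta f\ge-B\phi$ satisfies $\sup f\le C(B)(1+\int f\phi)$;
* every bounded subharmonic function is harmonic.

Suppose also that $|\Lambda F_{h_1}|\le C\phi$, that $\operatorname{tr}\Lambda F_{h_1}=0$, and that the right side of (11) is negative, possibly $-\infty$, for every proper nonzero saturated subsheaf on $X$. Then there is a metric $h$, mutually bounded with $h_1$, such that $\Lambda F_h=0$.

The hypotheses on $X$ hold with $\phi=r^{-2}t^{-3}$ on the ends. Indeed, $f+CB/t-\epsilon t$ is subharmonic there. So $\sup f$ is at most $CB$ plus the supremum over a fixed compact set, where the local mean value inequality applies. The same argument with $B=0$ shows that bounded subharmonic functions are constant.

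Let $\mathcal E_*$ be good and stable. Extend the metrics of Step 6 to a metric $h_1$ on $X$. The function $w=\operatorname{tr}i\Lambda F_{h_1}$ has compact support, and it has integral zero by (11).

The equation $\Delta\psi=w$ has a bounded solution. To see this, solve the Neumann problem on $\{t\le T\}$, normalized to have mean zero on a fixed connected compact domain containing $\operatorname{supp}w$ in its interior. The energy identity and the Poincaré inequality on that domain bound the solutions near $\operatorname{supp}w$. The maximum principle then bounds them everywhere, and we let $T\to\infty$.

After a bounded conformal change we may thus assume $\operatorname{tr}\Lambda F_{h_1}=0$. The metric $h_1$ is still an adapted instanton near infinity, and it is admissible by Lemma 3(b).

Let $U\subset E$ be a proper nonzero saturated subsheaf on $X$ for which the right side of (11) is finite. By Lemma 2(a), $U$ is admissible near infinity. By Theorem A, it has a parabolic extension $\mathcal U_*$ of degree zero on the curves at infinity. The sheaf $\mathcal U_0$ consists of the sections of $\mathcal E_0$ that lie in $U$, so it is a test subsheaf. By stability, (11) is negative.

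Mochizuki's theorem now gives an adapted instanton on $X$. It has finite energy by Lemma 3(b), and it is irreducible because $\mathcal E_*$ is stable.

**Energy.** The decay estimate follows from Proposition 5(a) and Lemma 3(b).

For the energy formula, note that $\mathcal E_0|_D$ is semistable of degree zero. Scaling the steps of its socle filtration gives, for each $\epsilon>0$, a smooth metric $h_\epsilon$ on $\mathcal E_0$ whose fibre curvature is at most $\epsilon$ near infinity. Write $h=h_\epsilon e^s$. For large $t$ we have $|s|\le Ct$, with $C$ independent of $\epsilon$, and $|F_h|\le\epsilon$.

The second bound in (5) gives $|\mathcal D|\le C\epsilon t$. Apply (4) on $X$ with the cutoff $\chi_T$ and let $T\to\infty$. We get
$$\Big|\int_X|F_h|^2+8\pi^2\int_{\bar X}\operatorname{ch}_2(\mathcal E_0)\Big|\le C\epsilon.$$
Now let $\epsilon\to0$. ∎

## 6. Proof of Corollary C

The two products clearly have fibred ends.

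**ALG and ALH spaces.** We use the structure theory of Chen and Chen [CC]. After a hyperkähler rotation, the end is a holomorphic elliptic fibration asymptotic to that of the flat model. Its fibres converge to a flat torus and its monodromy is finite. On the cyclic cover that kills the monodromy, the periods $(1,\tau(u))$ are holomorphic at $u=0$. We have $|d\zeta|\asymp r^{-1}$ and $|\mathrm{Rm}|=O(r^{-2})$. Here $r$ is comparable to the distance function in the ALG case, and $r=1$ in the ALH case. It remains to choose a zero section for which (1) holds.

Locally over the base, the period lattice defines two vertical holomorphic vector fields of bounded length, which generate an action of $T^2$. Interior estimates on local covers of balls of radius comparable to $r$ show that their covariant derivatives are $O(r^{-1})$. So the average $\bar\omega$ of $\omega$ under this action satisfies $\bar\omega\asymp\omega$ and $|\bar\omega-\omega|=O(r^{-1})$. It therefore suffices to check (1) for $\bar\omega$.

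Write $\bar\omega=A\,\eta_1\wedge\eta_2+\pi^*\omega_B$, where $A$ is the fibre area and $(\eta_1,\eta_2)$ is a $T^2$-connection. Then $\omega_B\asymp r^2\,i\,d\zeta\wedge d\bar\zeta$. Since $\bar\omega$ is closed, the connection is flat. Since $\bar\omega$ has type $(1,1)$, its leaves are holomorphic. Its holonomy around the end is an affine map of the torus.

If the linear part of the holonomy is a nontrivial rotation, the holonomy has a fixed point. Take the corresponding leaf as the zero section, and put $c_1=c_2=0$. Otherwise the holonomy is translation by $c_1+c_2\tau$, with $c_1,c_2$ real. For a leaf $\sigma$, take the single-valued section $\sigma-\frac{\zeta}{2\pi i}(c_1+c_2\tau)$.

The zero section extends the fibration to a smooth equivariant family $\bar N$. In both cases the leaves are
$$z=\tfrac{\zeta}{2\pi i}(c_1+c_2\tau)+a_1+a_2\tau,\qquad a_1,a_2\in\mathbb R .$$
For bounded $z$ and $\theta$ we have $a_2=O(t)$, while $d\tau/d\zeta=O(e^{-t})$. So the slopes $dz/d\zeta$ are bounded, which gives (1). The derivative bounds follow from interior regularity for Ricci-flat Kähler metrics that are uniformly equivalent to the Euclidean metric.

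**Statement 1.** Goodness implies polystability, as noted in Proposition 5. Conversely, suppose the weights are zero and the restriction is polystable. Then the arc $x$ in that proof is $O(u)$. Since $\beta=1$, the case $b=\beta$ of Lemma 4 applies at once, without any use of goodness. So an adapted model exists, and Theorem A shows that the bundle is good.

**Statement 2.** By Tsen's theorem, the map comes from a family of stable bundles over a Zariski open subset of $\mathbb P^1$. By Langton's theorem [L], this family extends to a fibrewise semistable bundle $\mathcal E$ on $\Sigma\times\mathbb P^1$.

Solve the Dirichlet problems on $\{t_0\le t\le T\}$, with boundary values given by a smooth metric on $\mathcal E$. After base change, compare the solutions with the model of Proposition 5(b), using (2) and the barrier $C(t+\log t)$. A subsequence converges to an instanton on the end that is $\sim$ to the model. It has finite energy by Lemma 3(b).

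Theorem A now gives a good parabolic extension of $\mathcal E|_{\Sigma\times\mathbb C}$. Shift all weights by one constant to make its parabolic degree zero. The general fibre is stable, so there is no proper nonzero test subsheaf. Theorem B provides the instanton. ∎

## References

[AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[AK] L. Álvarez-Cónsul, A. King, *A functorial construction of moduli of sheaves*, Invent. Math. 168 (2007).

[BGS] J.-M. Bismut, H. Gillet, C. Soulé, *Analytic torsion and holomorphic determinant bundles I*, Comm. Math. Phys. 115 (1988).

[BJ] O. Biquard, M. Jardim, *Asymptotic behaviour and the moduli space of doubly-periodic instantons*, J. Eur. Math. Soc. 3 (2001).

[BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

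[CC] G. Chen, X. Chen, *Gravitational instantons with faster than quadratic curvature decay I, III*, arXiv:1505.01790, arXiv:1603.08465.

[CH] B. Charbonneau, J. Hurtubise, *Spatially periodic instantons: Nahm transform and moduli*, arXiv:1712.05075.

[D] S. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.

[F] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[G] G.-Y. Guo, *Yang–Mills fields on cylindrical manifolds and holomorphic bundles I, II*, Comm. Math. Phys. 179 (1996).

[K] F. Kirwan, *Partial desingularisations of quotients of nonsingular varieties and their Betti numbers*, Ann. of Math. 122 (1985).

[L] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).

[M1] T. Mochizuki, *Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature*, Geom. Topol. 18 (2014), arXiv:1303.2394.

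[M2] T. Mochizuki, *Kobayashi–Hitchin correspondence for analytically stable bundles*, Trans. Amer. Math. Soc. 373 (2020), arXiv:1712.08978.

[MFK] D. Mumford, J. Fogarty, F. Kirwan, *Geometric Invariant Theory*, 3rd ed., Springer, 1994.

[O] B. Owens, *Instantons on cylindrical manifolds and stable bundles*, Geom. Topol. 5 (2001).

[S] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

[SE] H. Sá Earp, *$G_2$-instantons over asymptotically cylindrical manifolds*, arXiv:1101.0880.

[V] M. Van den Bergh, *Linearisations of binary and ternary forms*, J. Algebra 109 (1987).

[VW] S. Venugopalan, C. Woodward, *Classification of affine vortices*, arXiv:1301.7052.

[W] K. Wehrheim, *Energy identity for anti-self-dual instantons on $\mathbb C\times\Sigma$*, Math. Res. Lett. 13 (2006), arXiv:math/0503341.
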